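\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\bM}{\bar{M}}
\newcommand{\bfR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Concave elliptic equations on Riemannian manifolds]
{Classical and degenerate solvability of the Dirichlet problem for
concave elliptic equations on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that ellipticity, concavity and an admissible subsolution suffice to
solve the Dirichlet problem for $f(\lambda(\nabla^2u+\chi))=\psi$ on any
compact Riemannian manifold with boundary. In the nondegenerate case the
solution is classical, as conjectured by B.~Guan. In the degenerate case it
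is $C^{1,1}$ up to the boundary, with no condition on the curvature of the
manifold or of its boundary. Both results follow from an {\em a priori}
$C^2$ estimate whose constant does not depend on $f$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper $(\bM^n,g)$, $n\geq2$, is a compact connected
Riemannian manifold with interior $M$ and smooth boundary
$\partial M\neq\emptyset$, and $\chi$ is a smooth symmetric $(0,2)$ tensor
on $\bM$. We study the Dirichlet problem
\begin{equation}\label{DP}
f(\lambda(\nabla^2u+\chi))=\psi\;\;\mbox{in $\bM$},\qquad
u=\varphi\;\;\mbox{on $\partial M$},
\end{equation}
where $\lambda(\cdot)$ stands for the eigenvalues with respect to $g$. The
symmetric function $f$ is defined on an open convex symmetric cone
$\Gamma\neq\bfR^n$, with vertex at the origin, which contains the positive
cone $\Gamma_n$. A function $u\in C^2(\bM)$ is {\em admissible} if
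$\lambda(\nabla^2u+\chi)\in\Gamma$ on $\bM$. We extend $f$ to
$\partial\Gamma$ by upper limits, allowing the value $-\infty$. The basic
hypotheses, due to Caffarelli-Nirenberg-Spruck~\cite{CNS3}, are
\begin{enumerate}
\item[{\bf (a)}] {\em ellipticity}:
\begin{equation}\label{ell}
f\in C^\infty(\Gamma),\qquad f_i:=\partial f/\partial\lambda_i>0,\quad
1\leq i\leq n;
\end{equation}
\item[{\bf (b)}] {\em concavity}:
\begin{equation}\label{conc}
\mbox{$f$ is concave on $\Gamma$};
\end{equation}
\item[{\bf (c)}] {\em nondegeneracy}:
\begin{equation}\label{nondeg}
\inf_M\psi>\sup_{\partial\Gamma}f.
\end{equation}
\end{enumerate}

Under additional growth conditions on $f$, the problem was solved in
\cite{CNS3} and by Trudinger~\cite{Tr95} on suitably convex Euclidean
domains. Equations on manifolds were studied by Li~\cite{Li90},
Urbas~\cite{Ur02} and Guan~\cite{Guan14}. In \cite{Guan}, Guan allowed an
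arbitrary boundary and assumed instead that there is an admissible
{\em subsolution} $\ul u\in C^2(\bM)$:
\begin{equation}\label{sub}
f(\lambda(\nabla^2\ul u+\chi))\geq\psi\;\;\mbox{in $\bM$},\qquad
\ul u=\varphi\;\;\mbox{on $\partial M$}.
\end{equation}
He proved classical solvability under \eqref{ell}--\eqref{sub}, provided
that either $M$ has nonnegative sectional curvature or
\begin{equation}\label{extra}
\sum f_i\lambda_i\geq-\omega(|\lambda^-|)\sum f_i\quad
\mbox{on $\{\inf\psi\leq f\leq\sup\psi\}$}
\end{equation}
for some nondecreasing $\omega(t)=o(t)$. He conjectured that this proviso
is unnecessary. Yuan~\cite{Yuan26} has recently removed it when
$f(\lambda_1,\ldots,\lambda_n+t)\to+\infty$ as $t\to+\infty$, and also for
his pairs $(f,\Gamma)$ of type~2, which give uniformly elliptic equations.
See Pidaparthy-Rubinstein~\cite{PR} for related work on nondegenerate
convex subequations.

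When equality is allowed in \eqref{nondeg} one can only hope for a
$C^{1,1}$ solution, and the difficulty is to bound the double normal
derivative on $\partial M$. Beyond type~2, the general results known to us
restrict the principal curvatures $\kappa_1,\ldots,\kappa_{n-1}$ of
$\partial M$, in one of two opposite ways. Let $\Gamma_\infty$ be the
projection of $\Gamma$ to $\bfR^{n-1}$. Krylov~\cite{Kr94,Kr95} and
Ivochkina-Trudinger-Wang~\cite{ITW} work in $\bfR^n$ with the strict
convexity condition $(\kappa_1,\ldots,\kappa_{n-1})\in\Gamma_\infty$.
Yuan~\cite{Yuan22} works on manifolds with the concavity condition
$-(\kappa_1,\ldots,\kappa_{n-1})\in\ol{\Gamma_\infty}$, under which
$\varphi\in C^{2,1}$ is enough. Degenerate Monge-Amp\`ere equations have a
literature of their own; see \cite{CNS86,GTW,Guan98} for the real case, and
\cite{DS} and the preprint \cite{Pre}, which states a version with
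subsolutions, for the complex case.

Our main result proves Guan's conjecture, and solves the degenerate problem
under the same remaining hypotheses.

\begin{theorem}\label{thm1}
Let $\psi\in C^{1,1}(\bM)$ and $\varphi\in C^{3,1}(\partial M)$. Assume
\eqref{ell} and \eqref{conc}, and that there is an admissible subsolution
$\ul u\in C^2(\bM)$.

{\bf (i)} If \eqref{nondeg} holds, then \eqref{DP} has a unique admissible
solution $u$, and $u\in C^{3,\alpha}(\bM)$ for all $0<\alpha<1$. If
$\psi\in C^{k,\alpha}(\bM)$ and $\varphi\in C^{k+2,\alpha}(\partial M)$,
$k\geq2$, then $u\in C^{k+2,\alpha}(\bM)$. In particular $u$ is smooth when
the data are.

{\bf (ii)} If only $\inf_M\psi\geq\sup_{\partial\Gamma}f$, then there is a
unique $u\in C^{1,1}(\bM)$ with $u=\varphi$ on $\partial M$ such that,
almost everywhere, $\lambda(\nabla^2u+\chi)\in\ol\Gamma$ and
$f(\lambda(\nabla^2u+\chi))=\psi$.
\end{theorem}

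\begin{remark}
Here is an equation covered by (i) but by neither \cite{Guan} nor
\cite{Yuan26} on a general manifold. Let $n=3$,
$\Gamma=\{\lambda_i+\lambda_j>0,\ i<j\}$ and
\[ f=-\exp\sum_i(e^{-\lambda_i}-\lambda_i)
     -\sum_{i<j}(\lambda_i+\lambda_j)^{-1}. \]
Each level set contains points $(-t,s,s)$ with $t\to+\infty$ and
$2s\sim e^t$. There $\sum f_i\lambda_i\sim-t\sum f_i$, so \eqref{extra}
fails. The pair is not of type~2, and $f\to-1/(\lambda_1+\lambda_2)$ as
$\lambda_3\to+\infty$.
\end{remark}

Part (ii) is a special case of a result which needs neither smoothness nor
strict ellipticity of $f$, and no lower bound for $\psi$. Put
$\Gamma^\sigma=\{\lambda\in\Gamma:f(\lambda)>\sigma\}$.

\begin{theorem}\label{thm2}
Let $f:\Gamma\to\bfR$ be symmetric, concave and nondecreasing in each
variable, and let $\psi\in C^{1,1}(\bM)$,
$\varphi\in C^{3,1}(\partial M)$. Suppose that $\ul u\in C^2(\bM)$ equals
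$\varphi$ on $\partial M$ and
\begin{equation}\label{strict}
\lambda(\nabla^2\ul u+\chi)(x)\in\Gamma^{\psi(x)},\quad x\in\bM.
\end{equation}
Then there is a unique $u\in C^{1,1}(\bM)$ with $u=\varphi$ on $\partial M$
and
\begin{equation}\label{weak}
\lambda(\nabla^2u+\chi)(x)\in\partial\Gamma^{\psi(x)}\quad
\mbox{for a.e. $x\in M$}.
\end{equation}
\end{theorem}

This applies, for instance, to $f=\lambda_1+\cdots+\lambda_k$, the sum of
the $k$ smallest eigenvalues. For such equations continuous solutions were
constructed by Harvey-Lawson~\cite{HL} under boundary convexity conditions.

\begin{remark}
Theorem~\ref{thm2} is sharp in four respects, as the Appendix shows. The
solution need not be $C^2$. For $\alpha<1$ one cannot replace
$\varphi\in C^{3,1}$ by $C^{3,\alpha}$, or $\psi\in C^{1,1}$ by
$C^{1,\alpha}$. Nor can one replace $\Gamma^{\psi(x)}$ by its closure in
\eqref{strict}. Particular operators tolerate weaker conditions on $\psi$
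\cite{GTW,Lyu}; we do not address that question.
\end{remark}

Both theorems rest on the following estimates. Let $\one=(1,\ldots,1)$. Fix
$d\in C^\infty(\bM)$ with $d>0$ in $M$ and $|\nabla d|\leq1$, such that $d$
is the distance to $\partial M$ on a collar $\{d\leq\delta_0\}$.

\begin{theorem}\label{thm3}
Assume \eqref{ell} and \eqref{conc}. Let $u\in C^4(\bM)$ be an admissible
solution of \eqref{DP}. Suppose that $\ul u\in C^4(\bM)$ equals $\varphi$
on $\partial M$ and that, for some $\varepsilon>0$,
\begin{equation}\label{eps}
\lambda(\nabla^2\ul u+\chi)-\varepsilon\one\in\Gamma,\quad
f(\lambda(\nabla^2\ul u+\chi)-\varepsilon\one)\geq\psi+\varepsilon
\quad\mbox{in $\bM$}.
\end{equation}
Then $U=\nabla^2u+\chi$ and $u$ satisfy
{\bf (i)} the weak interior estimate
\begin{equation}\label{est1}
|U(x)|\leq\frac{C\max_{\partial M}|U|+C_\beta}{1+\log(1+d(x)/\beta)},
\quad x\in\bM,\;\;0<\beta\leq\beta_0,
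\end{equation}
{\bf (ii)} the boundary estimate
\begin{equation}\label{est2}
\max_{\partial M}|U|\leq C,
\end{equation}
{\bf (iii)} the gradient estimate
\begin{equation}\label{est3}
\max_{\bM}(|u|+|\nabla u|)\leq C.
\end{equation}
The constants $C$ and $\beta_0>0$ depend only on $(\bM,g)$, $\varepsilon$,
$|\chi|_{C^2}$, $|\psi|_{C^2}$ and $|\ul u|_{C^4}$, and $C_\beta$ depends
also on $\beta$. They do not depend on $f$ or $\Gamma$.
\end{theorem}

Together these give $|u|_{C^2(\bM)}\leq C$. The boundary bound
$C(1+\max|\nabla u|^2)$ asked for in \cite{Guan} follows a fortiori.

The plan of passing from a weak interior estimate to the double normal
derivative is Krylov's \cite{Kr94,Kr95}, as is the use of infinitesimal
rotations and dilations to vary the direction of differentiation; see also
\cite{ITW}. That method uses a fixed smooth defining function which is a
strict supersolution of the linearized equation, and this is where
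convexity of the boundary enters. In our setting $u-\ul u$ is such a
supersolution, but its second derivatives are the quantity to be estimated.
The function $d$ is smooth, but the linearized operator applied to it has
no sign. Our main new ingredient is the tensor \eqref{G}, which takes its
directions from $d$ and its weights from $u-\ul u$ and $d$. A suitable
dilation then cancels the term that has no sign. For \eqref{est3} we
replace the Bernstein method of \cite{Guan} by the two-point maximum
principle of Ishii-Lions~\cite{IL}, applied to the ordered eigenvalues.

We prove \eqref{est1}, \eqref{est2} and \eqref{est3} in Sections 2, 3
and~4, respectively. Sections 2 and 3 use \eqref{est3}, whose proof is
independent of the second order estimates. Theorems \ref{thm1} and
\ref{thm2} are deduced at the end of Section~4.

\section{Global estimates for second derivatives}

We work under the hypotheses of Theorem~\ref{thm3}, and $c,C$ denote
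positive constants of the kind described there. Bilinear forms are
identified with endomorphisms by means of $g$, and components refer to an
orthonormal frame $e_1,\ldots,e_n$. Put
\[ v=u-\ul u,\qquad \ul U=\nabla^2\ul u+\chi,\qquad
   \mbox{so that}\quad U=\nabla^2v+\ul U. \]
Let $\lambda_1\leq\cdots\leq\lambda_n$ be the eigenvalues of $U$. We recall
from \cite{CNS3} that $\sum\lambda_i>0$ on $\Gamma$, so that
$|U|\leq C\lambda_n$, and that $F(U)=f(\lambda(U))$ is concave. In a frame
diagonalizing $U$, the matrix $F^{ij}=\partial F/\partial U_{ij}$ is
diagonal with entries $f_1\geq\cdots\geq f_n>0$.

By \eqref{eps} and concavity,
$\varepsilon\leq F^{ij}(\ul U-\varepsilon I-U)_{ij}$. That is,
\begin{equation}\label{key}
-F^{ij}\nabla_{ij}v\geq\varepsilon\Big(1+\sum f_i\Big).
\end{equation}
We normalize the linearized operator by this quantity:
\[ a^{ij}=\frac{F^{ij}}{-F^{kl}\nabla_{kl}v},\qquad L=a^{ij}\nabla_{ij}. \]
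Let $a_1\geq\cdots\geq a_n$ be the eigenvalues of $a$. From \eqref{key} and
the differentiated equation,
\begin{equation}\label{norm}
Lv=-1,\qquad
\tr a+\Big|\sum a_i\lambda_i\Big|+|a^{ij}\nabla_kU_{ij}|\leq C.
\end{equation}
Since $L(v-cd)<0$ for small $c$, and $\Delta v\geq-C$, the maximum
principle gives
\begin{equation}\label{C0}
cd\leq v\leq C_0d,\qquad C_0\geq1.
\end{equation}

From here to the end of Section~3 we use \eqref{est3}. Set
\[ S=1+\sum a_i|\lambda_i|,\qquad Q=\sum a_i\lambda_i^2, \]
so that $S\leq C(1+\sqrt Q)$. For a vector $p$ we write
$|p|_a^2=a^{ij}p_ip_j$, and for a family of vectors $Z=(Z_1,\ldots,Z_n)$ we
write $|Z|_a^2=a^{ij}\langle Z_i,Z_j\rangle$. The Ricci identity gives
$\nabla_iU_{jk}=\nabla_kU_{ij}+O(1)$. Hence, for any vector field $Y$,
\begin{equation}\label{LY}
|L\nabla v|\leq C,\qquad |L(Yv)|\leq C|Y|_{C^2}S.
\end{equation}
Finally let
\[ \nu=\nabla d,\qquad D=\nabla^2d,\qquad \Pi=I-\nu\otimes\nu\geq0. \]
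On the collar, $\Pi$ is the projection onto $\nu^\perp$ and $D\nu=0$.

The first lemma is a global form of a barrier from \cite{Guan14,Guan}.

\begin{lemma}\label{barrier}
We have
\begin{equation}\label{mixed}
|\Pi\nabla v|\leq Cd\;\;\mbox{in $\bM$},\qquad
|U\Pi|\leq C\;\;\mbox{on $\partial M$}.
\end{equation}
Moreover, for each $b\geq1$ there is $\Psi\in C^2(\bM)$ with
\begin{equation}\label{Psi}
cd\leq\Psi\leq Cd,\qquad L\Psi+b|\nabla\Psi|_a\leq-S,
\end{equation}
where now $c$ and $C$ depend also on $b$.
\end{lemma}

\begin{proof}
Let $w=\Pi(\nabla v,\nabla v)$, which vanishes on $\partial M$. In a frame
diagonalizing $U$, \eqref{LY} gives
\[ Lw\geq2a^{ij}\Pi(\nabla_i\nabla v,\nabla_j\nabla v)-CS
     \geq\sum a_i\lambda_i^2(1-\nu_i^2)-CS. \]
There is an index $k$ such that $\nu_i^2\leq1/2$ for all $i\neq k$. By
\eqref{norm}, $S\leq C+2\sum_{i\neq k}a_i|\lambda_i|$, so
$S^2\leq C+C\sum_{i\neq k}a_i\lambda_i^2$. Therefore
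$Lw\geq cS^2-CS\geq S-C_1$, and the maximum principle gives $w\leq C_1v$.
Thus $\Psi_0=(C_1+1)v-w$ satisfies
\[ v\leq\Psi_0\leq Cv,\qquad L\Psi_0\leq-S. \]
If $Y$ is tangent to $\partial M$ and $|Y|_{C^2}\leq C$, then $Yv=0$ on
$\partial M$, so $|Yv|\leq C\Psi_0\leq Cd$ by \eqref{LY}. In particular
$|\nabla(Yv)|\leq C$ on $\partial M$. Taking $Y=\Pi Y_0$ with $Y_0$
arbitrary, we obtain \eqref{mixed}. Finally,
$-b^2|\nabla\Psi_0|_a^2+b|\nabla\Psi_0|_a\leq1/4\leq S/4$, so a large
multiple of $1-e^{-b^2\Psi_0}$ satisfies \eqref{Psi}.
\end{proof}

The next lemma says that no third derivatives of $u$ appear if the
direction of differentiation varies conformally to first order. Call an
endomorphism $X$ {\em conformal} if $X=P+rI$ with $P$ skew-symmetric and
$r\in\bfR$.

\begin{lemma}\label{second}
Let $\xi$ be a $C^2$ vector field near $x\in M$ such that
$\nabla_j\xi=Xe_j$ at $x$, with $X$ conformal. Then at $x$
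\[ L[U(\xi,\xi)]\geq2U(L\xi,\xi)-C(\tr a)|\xi||U\xi|
   -C(|\xi|^2+|X|^2)S. \]
\end{lemma}

\begin{proof}
We have
\[ \begin{aligned}
L[U(\xi,\xi)]-2U(L\xi,\xi)={}&a^{ij}(\nabla_{ij}U)(\xi,\xi)
 +4a^{ij}(\nabla_iU)(Xe_j,\xi)\\
 &+2a^{ij}U(Xe_i,Xe_j).
\end{aligned} \]
Let $U(t)$ be the matrix of $U$ in a parallel frame along $\exp_x(t\xi)$,
and let primes denote derivatives at $t=0$. By the Ricci identities,
$\nabla_{ijkl}v-\nabla_{klij}v$ is a sum of terms $\nabla R*\nabla v$ and
$R*\nabla_{pm}v$, where $p$ is one of $i,j,k,l$ and $m$ is contracted with
the curvature $R$. Hence
\[ a^{ij}(\nabla_{ij}U)(\xi,\xi)\geq\tr(aU'')-C(\tr a)|\xi||U\xi|
   -C|\xi|^2S. \]
Write $X=P+rI$. By \eqref{norm}, and since $aU$ is symmetric,
\[ \begin{aligned}
a^{ij}(\nabla_iU)(Xe_j,\xi)&=\tr(aU'P)+O(|X||\xi|),\\
a^{ij}U(Xe_i,Xe_j)&=\tr(aP^TUP)+O(r^2).
\end{aligned} \]
The matrix $W(t)=e^{-tP}U(t)e^{tP}$ satisfies
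$F(W(t))=\psi(\exp_x(t\xi))$. Differentiating twice and using concavity and
\eqref{key}, we get
\[ \begin{aligned}
-C|\xi|^2\leq\tr(aW'')={}&\tr(aU'')+4\tr(aU'P)\\
 &+2\tr(aP^TUP)+2\tr(aUP^2).
\end{aligned} \]
The last term is at most $C|X|^2S$ in absolute value, and the lemma follows.
\end{proof}

We now prove \eqref{est1}. Positive constants $A$, $N$, $\kappa\leq1$,
$\delta$ and $\beta_0\leq\min(\delta,1)$ will be fixed in this order. Until
one of them is fixed, $c$ and $C$ do not depend on it. For
$0<\beta\leq\beta_0$ define
\[ \begin{aligned}
h&=\beta+\frac{1-e^{-Nv}}{N},&
\theta_0&=(C_0+1)\log\Big(1+\frac d\beta\Big)-\log\frac h\beta,\\
\theta&=(1+\kappa\theta_0)e^{-Av},&
\zeta&=\gamma\big(1+8\max_{\bM}|\nabla v|^2+|\nabla v|^2\big),
\end{aligned} \]
where $\gamma=\exp(-AC_0\max d)$, and let
\begin{equation}\label{G}
G=(\theta+\zeta)I+\frac{\Pi}{h}.
\end{equation}
Since $h/\beta\leq1+C_0d/\beta\leq(1+d/\beta)^{C_0}$, we have
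\begin{equation}\label{theta}
\theta\geq\gamma\big(1+\kappa\log(1+d/\beta)\big).
\end{equation}

Let $K>0$ be the least number such that $U\leq KG^{-1}$ on $\bM$. Then
$\lambda_n\leq K/\theta$, so by \eqref{theta} it suffices to show that
\begin{equation}\label{goal}
K\leq C\max_{\partial M}|U|+C_\beta.
\end{equation}
There are a point $x_0$ and a unit vector $\eta$ at $x_0$ such that
$U\xi=K\eta$, where $\xi=G\eta$. On $\partial M$ we have $\theta=1$,
$h=\beta$ and, by \eqref{mixed},
\[ U\leq(\max_{\partial M}|U|+C)\,\nu\otimes\nu+C\Pi,\qquad
   G^{-1}\geq c\,\nu\otimes\nu+c\beta\Pi. \]
So \eqref{goal} holds if $x_0\in\partial M$.

Assume that $x_0\in M$. All the remaining computations are made at $x_0$.
We write $E$ for any quantity of the form $C_\beta(1+\sqrt Q)/K$, where
$C_\beta$ may depend on all the parameters. Our aim is the inequality
\begin{equation}\label{aim}
1+\frac\gamma2Q\leq E,
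\end{equation}
which implies $K\leq C_\beta$. Note that
$K^2|\eta|_a^2=|U\xi|_a^2\leq|\xi|^2Q$. Hence
\begin{equation}\label{eta}
|\eta|_a+|\eta|_a^2+S/K\leq E.
\end{equation}

\smallskip
{\em Step 1. The basic inequality.}
Let $X$ be conformal with $|X|\leq C_\beta$, and put
$Z_j=Xe_j-(\nabla_jG)\eta$. Extend $\eta$ to a vector field with
$\nabla_j\eta=G^{-1}Z_j$ at $x_0$, and set $\xi=G\eta$ near $x_0$. Then
$\nabla_j\xi=Xe_j$ at $x_0$. The function $KG(\eta,\eta)-U(\xi,\xi)$ is
nonnegative and vanishes at $x_0$, so $L$ applied to it is nonnegative
there. Also $U(L\xi,\xi)=K\langle L\xi,\eta\rangle$, and the product rule
gives
\[ L[G(\eta,\eta)]-2\langle L\xi,\eta\rangle
   =-(LG)(\eta,\eta)+2a^{ij}G(\nabla_i\eta,\nabla_j\eta). \]
Lemma~\ref{second} therefore yields
\begin{equation}\label{basic}
(LG)(\eta,\eta)-2a^{ij}G^{-1}(Z_i,Z_j)\leq C|G\eta|+E.
\end{equation}

We take
\[ Xe_j=(\nabla_j\theta)\eta-\eta_j\nabla\theta+X'e_j. \]
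The first two terms form a skew-symmetric map; they play the part of
Urbas' use of concavity in \cite{Ur02}. The conformal map $X'$, with
$|X'|\leq C_\beta$, is chosen below, together with a decomposition
\begin{equation}\label{split}
X'e_j-\big(\nabla_j(\Pi/h)\big)\eta=y_j+\frac{z_j}{h},
\end{equation}
in which either $z=0$, or $x_0$ lies in the collar and all $z_j\perp\nu$.
Thus $Z_j=(y_j-\eta_j\nabla\theta)+z_j/h-(\nabla_j\zeta)\eta$. We use the
formula $G^{-1}(p,p)=\sup_q\{2\langle p,q\rangle-G(q,q)\}$ and match these
three pieces of $Z_j$ with the summands $\theta I$, $\Pi/h$, $\zeta I$ of
$G$. With \eqref{eta} this gives
\[ 2a^{ij}G^{-1}(Z_i,Z_j)\leq\frac4\theta|y|_a^2+\frac2h|z|_a^2
   +\frac2\zeta|\nabla\zeta|_a^2+E. \]
By \eqref{LY}, the definition of $\zeta$, and $Lv=-1$,
\[ \begin{aligned}
L\zeta-\frac2\zeta|\nabla\zeta|_a^2
 &\geq\gamma|\nabla^2v|_a^2-C\gamma\geq\frac\gamma2Q-C\gamma,\\
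L\theta&\geq A\theta+\kappa e^{-Av}J,\qquad
J:=L\theta_0-2A\,a(\nabla\theta_0,\nabla v).
\end{aligned} \]
Moreover $\gamma\leq\theta$ and $|G\eta|\leq C\theta+|\Pi\eta|/h$. We fix
$A$ so large that $(A-1)\theta$ absorbs all the terms $C\theta$ and
$C\gamma$. Then \eqref{basic} becomes
\begin{equation}\label{master}
\theta+\frac\gamma2Q+\kappa e^{-Av}J+H
\leq\frac{C|\Pi\eta|}{h}+\frac4\theta|y|_a^2+E,
\end{equation}
where
\[ H:=\big(L(\Pi/h)\big)(\eta,\eta)-\frac2h|z|_a^2. \]

\smallskip
{\em Step 2. The case $d(x_0)<\delta$.}
We require $\delta\leq\delta_0$ and $NC_0\delta\leq1/2$. Then
$e^{-Nv}\geq1/2$ and
\[ c(d+\beta)\leq h\leq C(d+\beta)\leq C\delta. \]
Write $\eta=\tau+\eta_\nu\nu$ with $\tau=\Pi\eta$, so that
$\eta_\nu^2=1-|\tau|^2$. Since $|\nu-\eta_\nu\eta|=|\tau|$, \eqref{eta} and
\eqref{mixed} give
\begin{equation}\label{small}
|\nu|_a\leq C|\tau|+|\eta|_a,\qquad
|\nabla h|_a\leq|\nabla v|_a\leq C(|\tau|+h)+E.
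\end{equation}

We have $(\nabla_j\Pi)\eta=-\eta_\nu De_j-(D\tau)_j\nu$, and so
\[ \big(\nabla_j(\Pi/h)\big)\eta=-\frac1h\big(z_j^0+(D\tau)_j\nu\big),\qquad
   z_j^0:=\frac{\nabla_jh}{h}\tau+\eta_\nu De_j. \]
From $|\nu|=1$ we get $\langle L\nu,\nu\rangle=-|D|_a^2$, whence
$(L\Pi)(\eta,\eta)=2\eta_\nu^2|D|_a^2+O(|\tau|)$. Therefore
\begin{equation}\label{LPi}
\begin{aligned}
\big(L(\Pi/h)\big)(\eta,\eta)
={}&|\tau|^2\Big(\frac{2|\nabla h|_a^2}{h^3}-\frac{Lh}{h^2}\Big)
 +\frac{4\eta_\nu}{h^2}a(\nabla h,D\tau)
 +\frac{(L\Pi)(\eta,\eta)}{h}\\
={}&\frac2h|z^0|_a^2-\frac{|\tau|^2}{h^2}Lh+O\Big(\frac{|\tau|}{h}\Big).
\end{aligned}
\end{equation}

For a number $t\in[0,1]$ to be chosen, let $X'$ be the conformal map
\[ X'e_j=\frac1h\big(\nu_jD\tau-(D\tau)_j\nu\big)
        +\frac th\big(\eta_\nu e_j+\tau_j\nu-\nu_j\tau\big). \]
Since $\eta_\nu e_j+\tau_j\nu=\eta_\nu\Pi e_j+\eta_j\nu$, the decomposition
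\eqref{split} holds with
\[ y_j=\frac th\eta_j\nu,\qquad z=z^0+z^1,\qquad
   z_j^1=\nu_j(D\tau-t\tau)+t\eta_\nu\Pi e_j. \]
Here $|y|_a^2\leq E$ by \eqref{eta}, and $|z^1|_a^2\leq C(|\tau|^2+t^2)$.
Furthermore,
\[ \begin{aligned}
a^{ij}\langle z_i^0,z_j^1\rangle
={}&\frac{a(\nabla h,\nu)}{h}\langle\tau,D\tau-t\tau\rangle
 +\frac{t\eta_\nu}{h}a(\nabla h,\tau)\\
 &+\eta_\nu a\big(\nu,D(D\tau-t\tau)\big)+t\eta_\nu^2Ld\\
\leq{}&tLd+\frac{C|\nabla h|_a}{h}\big(|\tau|^2+t|\tau|\big)+C|\tau|.
\end{aligned} \]
Combining this with \eqref{LPi} and \eqref{small}, we obtain
\[ H\geq\frac{|\tau|^2}{h^2}\big(-Lh-C_2|\nabla h|_a-Ct\big)
   -\frac{4t}{h}Ld-\frac{C(|\tau|+t^2)}{h}-E. \]
Fix $N=C_2^2$. Then
\[ -Lh-C_2|\nabla h|_a
   =e^{-Nv}\big(1+N|\nabla v|_a^2-C_2|\nabla v|_a\big)\geq\frac14, \]
so that
\begin{equation}\label{H}
H\geq\Big(\frac14-Ct\Big)\frac{|\tau|^2}{h^2}-\frac{4t}{h}Ld
   -\frac{C(|\tau|+t^2)}{h}-E.
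\end{equation}

Next, $-L\log h\geq-Lh/h\geq1/(2h)$. By \eqref{small} we also have
$|\nu|_a^2\leq C|\tau|^2+E$ and $|\nabla\theta_0|_a\leq C(1+|\tau|/h)+E$.
Hence
\begin{equation}\label{J}
J\geq\frac{(C_0+1)Ld}{d+\beta}+\frac1{2h}-\frac{C|\tau|^2}{h^2}-C-E.
\end{equation}
The only terms of order $1/h$ that are still uncontrolled are the multiples
of $Ld$ in \eqref{H} and \eqref{J}. They cancel in \eqref{master} if we
take
\[ t=\frac{(C_0+1)\kappa he^{-Av}}{4(d+\beta)}\leq C\kappa. \]
What remains is
\[ \frac\gamma2Q+\Big(\frac14-C\kappa\Big)\frac{|\tau|^2}{h^2}
   +\frac{c\kappa-C\kappa^2}{h}\leq\frac{C|\tau|}{h}+C+E. \]
Fix $\kappa$ so small that $t\leq1$, $C\kappa\leq1/8$ and
$C\kappa\leq c/2$. The term $C|\tau|/h$ is then absorbed at the cost of a
constant, and
\[ \frac\gamma2Q+\frac{c\kappa}{2h}\leq C+E. \]
Since $h\leq C\delta$, this gives \eqref{aim} once $\delta$ is fixed small
enough.

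\smallskip
{\em Step 3. The case $d(x_0)\geq\delta$.}
Take $X'=0$ and $z=0$. Now $h\geq c$, so $J$, $H$ and $y$ are bounded
independently of $\beta$. Thus \eqref{master} gives
$\theta+\gamma Q/2\leq C+E$. By \eqref{theta},
$\theta\geq\gamma\kappa\log(1+\delta/\beta_0)\geq C+1$ when $\beta_0$ is
small enough, and \eqref{aim} follows again.

This proves \eqref{goal}, and hence \eqref{est1}.

\section{Second order boundary estimates}

In this section we prove \eqref{est2}. Let $\Lambda=1+\max_{\bM}|U|$.
Taking $\beta=\beta_0$ in \eqref{est1}, we have
\begin{equation}\label{Lam}
\Lambda\leq C\max_{\partial M}|U|+C.
\end{equation}
By \eqref{mixed} and $\tr U>0$, it remains to bound $U(\nu,\nu)$ from above
on $\partial M$. As in \cite{ITW}, we first show that the normal derivative
$v_\nu=\langle\nabla v,\nu\rangle$ is semiconcave along the boundary. Below,
$\delta$ is a new parameter and $C$ does not depend on it.

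\begin{lemma}\label{semi}
For all sufficiently small $\delta>0$, the intrinsic Hessian of $v_\nu$ on
$\partial M$ is at most $(C\delta\Lambda+C_\delta)g$.
\end{lemma}

\begin{proof}
In the collar let $T$ be the restriction of $\nabla^2v-v_\nu D$ to
$\nu^\perp$. This is the intrinsic Hessian of $v$ on the level sets of $d$,
so $T=0$ on $\partial M$. Let $\Psi$ be as in \eqref{Psi}, with a uniform
constant $b$ specified below. For $0<s\leq\delta\leq\delta_0$ set
\[ K=\max\Big\{\frac{T(\xi,\xi)}{\Psi+s}:\;d\leq\delta,\;\xi\perp\nu,\;
   |\xi|=1\Big\}. \]
We claim that, uniformly in $s$,
\begin{equation}\label{Kb}
K\leq C\delta\Lambda+C_\delta.
\end{equation}
We may assume that $K>0$. Then the maximum is attained at some $(x_0,\xi)$
with $x_0\notin\partial M$.

If $d(x_0)=\delta$, choose $\beta\leq\beta_0$ with
$\log(1+\delta/\beta)\geq\delta^{-2}$. By \eqref{est1},
$T(\xi,\xi)\leq C\delta^2\Lambda+C_\delta$. Since $\Psi\geq c\delta$ at
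$x_0$, this gives \eqref{Kb}.

Suppose that $0<d(x_0)<\delta$. Extend $\xi$ to a vector field with bounded
$C^2$ norm such that
\[ \nabla_j\xi=\nu_jD\xi-(D\xi)_j\nu\quad\mbox{at $x_0$}. \]
This derivative is skew-symmetric, and it makes $\langle\xi,\nu\rangle$
vanish to second order at $x_0$. Replacing $\xi$ by $\Pi\xi$ therefore
preserves its $1$-jet at $x_0$, and we may assume $\xi\perp\nu$ near $x_0$.
Choose $b$ to be a uniform bound for $2|\nabla|\xi|^2|_a$ at $x_0$. For
small $\delta$, \eqref{Psi} gives
\[ L\big[(\Psi+s)|\xi|^2\big]\leq L\Psi+b|\nabla\Psi|_a+C\delta\leq-S/2. \]
On the other hand, $T(\xi,\xi)=U(\xi,\xi)-\ul U(\xi,\xi)-Yv$ with
$Y=D(\xi,\xi)\nu$, and $|L\xi|\leq C\tr a$. By Lemma~\ref{second} and
\eqref{LY},
\[ L[T(\xi,\xi)]\geq-C(\tr a)|U\xi|-CS. \]
The function $K(\Psi+s)|\xi|^2-T(\xi,\xi)$ has a local minimum at $x_0$.
Hence
\begin{equation}\label{KS}
KS\leq C(\tr a)|U\xi|+CS.
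\end{equation}

Let $\ell=\max(0,-\lambda_1)$. Since $a_1\geq\tr a/n$, we have
$\ell\tr a\leq nS$. Also $0\leq U+\ell I\leq2\Lambda I$, and
$U(\xi,\xi)\leq CK\delta+C$. Therefore
\[ |(U+\ell I)\xi|^2\leq2\Lambda\big(U(\xi,\xi)+\ell\big)
   \leq C\Lambda(K\delta+1+\ell), \]
and consequently
\[ (\tr a)|U\xi|\leq nS+C\sqrt{\Lambda(K\delta+S)}
   \leq CS\big(\sqrt{\Lambda K\delta}+\sqrt\Lambda\big). \]
Inserting this in \eqref{KS}, we find
$K\leq C\delta\Lambda+C\sqrt\Lambda\leq C\delta\Lambda+C/\delta$. This
proves \eqref{Kb}.

Letting $s\to0$, we obtain $T\leq(C\delta\Lambda+C_\delta)\,d\,g$ on
$\nu^\perp$ for $d\leq\delta$. In Fermi coordinates $(x',d)$,
\[ T_{kl}=\partial_k\partial_lv-\sum_{m<n}\hat\Gamma_{kl}^m(x',d)\,
   \partial_mv,\qquad k,l<n, \]
where $\hat\Gamma$ denotes the Christoffel symbols of the level sets. Since
$v(x',0)=0$, the quotient $T/d$ converges as $d\to0$ to the Hessian of
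$v_\nu$ on $\partial M$. The lemma follows.
\end{proof}

Let $B=C\delta\Lambda+C_\delta\geq1$ be the bound in Lemma~\ref{semi}, and
fix $x_0\in\partial M$. By \eqref{est3} and \eqref{mixed}, $v_\nu$ is
bounded in $C^1(\partial M)$. Taylor's formula in normal coordinates of
$\partial M$ at $x_0$, together with a cut-off, therefore gives
$q\in C^\infty(\bM)$ with
\[ |q|_{C^2}\leq CB,\qquad q\geq v_\nu\;\;\mbox{on $\partial M$},\qquad
   q(x_0)=v_\nu(x_0). \]
By \eqref{LY} and \eqref{Psi}, $L(q+C'B\Psi-v_\nu)\leq0$ in $M$ for a large
uniform $C'$. So $v_\nu\leq q+C'B\Psi$ in $\bM$, with equality at $x_0$.
Differentiating in the direction $\nu$, we get
$\nabla^2v(\nu,\nu)\leq CB$ at $x_0$. In view of \eqref{Lam},
\[ \max_{\partial M}|U|\leq C\delta\max_{\partial M}|U|+C_\delta. \]
We fix $\delta$ with $C\delta\leq1/2$, and \eqref{est2} follows.

\section{Gradient estimates and proofs of Theorems \ref{thm1} and \ref{thm2}}

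We first prove \eqref{est3}, using only \eqref{key} and \eqref{C0} from the
preceding sections. Embed $\bM$ isometrically in a closed Riemannian
$n$-manifold with distance function $\rho$, and extend $d$, $\psi$ and
$\ul U$ to it with controlled $C^1$ norms. Let $R\leq1$ be smaller than the
injectivity radius, and let $K\geq1$. In this argument $C$ is independent
of $R$ and $K$. Put $\omega(r)=K(r-r^2/(4R))$, so that
$K/2\leq\omega'\leq K$ on $[0,R]$. Consider
\[ \Phi(x,y)=v(x)-v(y)-\omega(\rho(x,y)),\qquad
   x,y\in\bM,\;\;\rho(x,y)\leq R. \]
We show that $\Phi\leq0$ when $R$ is small and $K=C'/R$ with $C'$ large.
This gives $|\nabla v|\leq K$, and with \eqref{C0} it proves \eqref{est3}.

By \eqref{C0}, $\Phi\leq0$ if $\rho=0$, if $\rho=R$, or if one of the two
points lies on $\partial M$. Suppose that $\Phi$ has a positive maximum at
$(x,y)$. Then $x,y\in M$ and $0<r:=\rho(x,y)<R$. Identify $T_yM$ with
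$T_xM$ by parallel transport along the minimizing geodesic. The second
variation formula, applied to the field which interpolates linearly between
two vectors $\xi$ and $\xi'$, gives
\[ \frac{d^2}{dt^2}\Big|_{t=0}\rho(\exp_xt\xi,\exp_yt\xi')
   \leq\frac{|\xi-\xi'|^2}{r}+Cr(|\xi|^2+|\xi'|^2). \]
Since $\omega''<0$, it follows that
\begin{equation}\label{two}
\nabla^2v(x)(\xi,\xi)-\nabla^2v(y)(\xi',\xi')
\leq\frac Kr|\xi-\xi'|^2+CKr(|\xi|^2+|\xi'|^2).
\end{equation}

Let $\mu=\lambda(U(x))$ and $\lambda=\lambda(U(y))$, both in increasing
order. Moving $x$ alone along the geodesic, we see that $\nabla^2v(x)$ has
an eigenvalue at most $\omega''=-K/(2R)$. So for large $C'$,
\begin{equation}\label{mu}
\mu_1\leq-\frac K{3R}.
\end{equation}
Taking $\xi=\xi'$ in \eqref{two} gives $U(x)\leq U(y)+CKrI$, whence
\begin{equation}\label{all}
\mu_i\leq\lambda_i+CKr,\qquad1\leq i\leq n.
\end{equation}
For $i=1$ we can do better. Let $\xi'$ be a unit eigenvector of $U(y)$ for
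$\lambda_1$, and let $\xi=(1-s)\xi'$ with $s=r/(6R)\leq1/6$. By
\eqref{two},
\[ (1-s)^2\mu_1\leq\lambda_1+\frac{Ks^2}{r}+Cs+CKr. \]
By \eqref{mu}, $Ks^2/r\leq s|\mu_1|/2$, and $Cs\leq s|\mu_1|/3$ for large
$C'$. As $\mu_1<0$ and $2s-s^2\geq11s/6$, we obtain
\begin{equation}\label{gain}
\mu_1-\lambda_1\leq-s|\mu_1|+CKr.
\end{equation}

Write $f_i=f_i(\lambda)$, and recall that $f_1$ is the largest of these.
Concavity, \eqref{all} and \eqref{gain} give
\[ -Cr\leq\psi(x)-\psi(y)\leq\sum f_i(\mu_i-\lambda_i)
   \leq-sf_1|\mu_1|+CKrf_1. \]
Dividing by $s$ and using $K\leq3R|\mu_1|$, we get
$f_1|\mu_1|\leq CR+CR^2f_1|\mu_1|$. Thus $f_1|\mu_1|\leq CR$ if $R$ is
small. On the other hand, \eqref{key} at $y$, \eqref{all} and \eqref{mu}
give
\[ \varepsilon\leq\sum f_i(C-\lambda_i)\leq nf_1(C+|\mu_1|+CKr)
   \leq Cf_1|\mu_1|. \]
Hence $\varepsilon\leq CR$, which is false for small $R$. The proof of
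Theorem~\ref{thm3} is complete.

\medskip

To apply Theorem~\ref{thm3} we need a strict subsolution. The next lemma
shows that this costs nothing. Morse functions have been used by Yuan to
construct admissible functions; see \cite{Yuan26}.

\begin{lemma}\label{perturb}
Assume \eqref{ell}, and let $\ul u\in C^2(\bM)$ be admissible. There is
$w\in C^\infty(\bM)$, vanishing on $\partial M$, such that $\ul u+w$ is
admissible and $F(\ul U+\nabla^2w)>F(\ul U)$ on $\bM$.
\end{lemma}

\begin{proof}
The operator $\ul L=F^{ij}(\ul U)\nabla_{ij}$ has continuous positive
definite coefficients. It suffices to find a smooth $w$ with $w=0$ on
$\partial M$ and $\ul Lw>0$ on $\bM$, and to multiply it by a small number.

Solve $\Delta w_0=1$ with $w_0=0$ on $\partial M$. By Hopf's lemma $w_0$
has no critical points near $\partial M$. After a small perturbation
supported in $M$, it is a Morse function with $\Delta w_0>0$. So at each
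critical point $p$ its Hessian has an eigenvalue $\mu>0$, with a unit
eigenvector $e$. Compose $w_0$ with a diffeomorphism which is the identity
outside a small neighborhood of $p$, fixes $p$, and has differential
$I+s\,e\otimes e$ there. The critical set is unchanged, and the Hessian at
$p$ increases by $(2s+s^2)\mu\,e\otimes e$. Taking $s$ large at each of the
finitely many critical points, we arrange that $\ul Lw_0>0$ wherever
$\nabla w_0=0$. Then $w=e^{Aw_0}-1$ works for large $A$.
\end{proof}

We also need to regularize the data. Let $f$, $\psi$, $\varphi$, $\ul u$ be
as in Theorem~\ref{thm2}. For a function $\phi$ on $\partial M$, let
$\hat\phi$ be its extension which is constant along normals, multiplied by
a fixed cut-off. The function $\ul u-\hat\varphi$ can be approximated in
$C^2$ by smooth functions $w$ vanishing on $\partial M$: take a smooth
approximation and subtract the extension of its boundary values. Fix such a
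$w$, close enough to $\ul u-\hat\varphi$. Choose smooth $\varphi_k\to\varphi$
in $C^3$, bounded in $C^4$, and smooth $\psi_k\to\psi$ in $C^0$, bounded in
$C^2$. Then $\ul u_k=w+\hat\varphi_k$ is bounded in $C^4$. Moreover there
are $\varepsilon>0$ and a compact set $\mathcal K\subset\Gamma$ such that,
for large $k$,
\begin{equation}\label{reg}
\lambda(\nabla^2\ul u_k+\chi)-\varepsilon\one\in\mathcal K,\qquad
f(\lambda(\nabla^2\ul u_k+\chi)-\varepsilon\one)\geq\psi_k+2\varepsilon.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1} {\rm(i)}]
Suppose first that $\psi$ and $\ul u$ are smooth. Consider \eqref{DP} with
right-hand side $\psi^t=t\psi+(1-t)F(\ul U)$, $0\leq t\leq1$. For $t=0$ it
is solved by $\ul u$, and the set of $t$ for which it has a smooth
admissible solution is open by the implicit function theorem. Since
$\psi\leq\psi^t\leq F(\ul U)$, the function $\ul u+w$ of
Lemma~\ref{perturb} satisfies \eqref{eps} for all $\psi^t$ with one
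$\varepsilon$. So Theorem~\ref{thm3} bounds the solutions in $C^2(\bM)$. By
\eqref{nondeg} their eigenvalues stay in a compact subset of $\Gamma$, where
the equation is uniformly elliptic and concave. The Evans-Krylov theorem
\cite[Chapter 17]{GT} then bounds them in $C^{2,\alpha_0}(\bM)$, for some
$\alpha_0>0$, in terms of that subset, the $C^2$ bound, and the $C^2$ and
$C^4$ norms of the right-hand side and boundary data. Schauder theory gives
all higher estimates, so the set of such $t$ is closed and contains $1$.

In general, Lemma~\ref{perturb} lets us assume \eqref{strict}. Let $u_k$ be
the smooth solution with data $\psi_k,\varphi_k$. By \eqref{reg} the same
estimates bound $u_k$ in $C^{2,\alpha_0}(\bM)$, and a subsequence converges
to an admissible solution. Its stated regularity follows from Schauder
theory, and its uniqueness from the maximum principle.
\end{proof}

For Theorem~\ref{thm2} we use the following consequence of concavity along
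segments ending in $\Gamma^\sigma$:
\begin{equation}\label{closure}
\ol{\Gamma^\sigma}=\{\lambda\in\ol\Gamma:f(\lambda)\geq\sigma\}
\quad\mbox{if $\Gamma^\sigma\neq\emptyset$}.
\end{equation}

\begin{lemma}\label{comp}
Let $f$ be as in Theorem~\ref{thm2}, let $\psi\in C^0(\bM)$, and suppose
that some $\ul u\in C^2(\bM)$ satisfies \eqref{strict}. Let
$u_1,u_2\in C^0(\bM)\cap W^{2,p}_{\rm loc}(M)$, $p>n$, and
$U_i=\nabla^2u_i+\chi$. If $\lambda(U_1)\in\ol{\Gamma^\psi}$ and
$\lambda(U_2)\notin\Gamma^\psi$ almost everywhere, and $u_1\leq u_2$ on
$\partial M$, then $u_1\leq u_2$ in $\bM$.
\end{lemma}

\begin{proof}
Otherwise $w=(1-t)u_1+t\ul u-u_2$ has an interior maximum for some small
$t>0$. Choose $\varepsilon>0$ with
$\lambda(\ul U)-\varepsilon\one\in\Gamma^\psi$ on $\bM$. By Bony's maximum
principle \cite{Bony}, the largest eigenvalue of $\nabla^2w$ has
nonpositive essential lower limit at the maximum point. So
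\[ U_2\geq(1-t)U_1+t(\ul U-\varepsilon I) \]
on a set of positive measure. The symmetric matrices with eigenvalues in
$\Gamma^\sigma$ form an open convex set, which is stable under adding
nonnegative matrices. Hence $\lambda(U_2)\in\Gamma^\psi$ almost everywhere
on that set, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Uniqueness follows from Lemma~\ref{comp}. For existence we approximate $f$.
Let $\Gamma^*\subset\ol{\Gamma_n}$ be the closed dual cone of $\Gamma$,
which contains $\one$, and put
\[ \phi(\lambda)=-\int_{\Gamma^*}e^{-\lambda\cdot y}\,dy,\qquad
   \lambda\in\Gamma, \]
using Lebesgue measure on the linear span of $\Gamma^*$. This function is
symmetric and satisfies \eqref{ell} and \eqref{conc}. If
$\lambda\in\partial\Gamma$, the integrand is constant in some direction
$y_0\in\Gamma^*\setminus\{0\}$, so the integral diverges. By Fatou's lemma,
$\phi\to-\infty$ at $\partial\Gamma$. With symmetric mollifiers $j_k$
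supported in $(0,1/k)^n$, define
\[ f^{(k)}(\lambda)=\int f(\lambda+y)j_k(y)\,dy+\frac1k\phi(\lambda). \]
Then $f^{(k)}$ is symmetric, satisfies \eqref{ell} and \eqref{conc}, tends
to $-\infty$ at $\partial\Gamma$, and converges to $f$ locally uniformly in
$\Gamma$. By \eqref{reg}, for large $k$ the function $\ul u_k$ satisfies
\eqref{eps} for $f^{(k)}$ and $\psi_k$, with $\varepsilon$ independent of
$k$. Theorem~\ref{thm1} (i) gives smooth solutions $u_k$ for the data
$f^{(k)},\psi_k,\varphi_k$. Since the constants in Theorem~\ref{thm3} do
not depend on the operator, $|u_k|_{C^2}\leq C$. A subsequence converges in
$C^1$ to some $u\in C^{1,1}(\bM)$ with $u=\varphi$ on $\partial M$.

Let $x\in M$ be a point where $u$ is twice differentiable, and let
$\lambda=\lambda(U(x))$. For $t\neq0$ choose a smooth function $q_t$ with
the same $1$-jet as $u$ at $x$ and with Hessian $\nabla^2u(x)+tg$ there.

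If $t>0$, then $u_k-q_t$ has local maxima at points $x_k\to x$. So
$\lambda(\nabla^2u_k+\chi)(x_k)\leq\lambda+2t\one$ componentwise for large
$k$. It follows that $\lambda+2t\one\in\Gamma$ and
$f(\lambda+2t\one)\geq\psi(x)$. Letting $t\to0$ and using \eqref{closure},
we get $\lambda\in\ol{\Gamma^{\psi(x)}}$.

If $\lambda$ were in $\Gamma^{\psi(x)}$, so would be $\lambda+2t\one$ for
some $t<0$. Then $u_k-q_t$ has local minima at points $x_k\to x$, and
$\psi_k(x_k)\geq f^{(k)}(\lambda+2t\one)$ for large $k$. In the limit this
gives $\psi(x)\geq f(\lambda+2t\one)$, a contradiction. This proves
\eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1} {\rm(ii)}]
By Lemma~\ref{perturb} we may assume \eqref{strict}. If
$\sigma\geq\sup_{\partial\Gamma}f$ and $\Gamma^\sigma\neq\emptyset$, then
$\partial\Gamma^\sigma=\{\lambda\in\ol\Gamma:f(\lambda)=\sigma\}$ by
\eqref{closure}. So the assertion is that of Theorem~\ref{thm2}.
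\end{proof}

\section{Appendix. Sharpness of Theorem~\ref{thm2}}

In the following examples $M\subset\bfR^2$ has coordinates $(x,y)$,
$\chi=0$, $\Gamma$ is the positive quadrant and
$f=\min(\lambda_1,\lambda_2)$. In the first three $M$ is the unit disc, on
which any $\varphi\in C^2$ has an extension satisfying \eqref{strict}. The
first two are classical; see \cite{CNS86} for the second.

\smallskip
{\bf (a)} {\em Regularity of the solution.} Let $\psi=0$. The function
\[ u=\big((2x^2-1)^+\big)^2+\big((2y^2-1)^+\big)^2 \]
solves \eqref{weak} with the analytic boundary values $(2x^2-1)^2$. It is
not $C^2$.

\smallskip
{\bf (b)} {\em Regularity of $\varphi$.} Let $\psi=0$ and $0<s<1/2$. The
function $u=(1+x)^{2-s}$ solves \eqref{weak}, has boundary values in
$C^{3,1-2s}$, and is not in $C^{1,1}(\bM)$. By Lemma~\ref{comp} there is no
solution in $C^{1,1}(\bM)$.

\smallskip
{\bf (c)} {\em Regularity of $\psi$.} Let $1/2<\alpha<1$ and
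$\psi=2-|y|^{1+\alpha}$. Take $\phi\geq0$ in $C_c^\infty(-1/2,1/2)$ with
$\phi(0)>0$, so that $\phi'^2\leq C\phi$, and put
\[ w=x^2+y^2+c|y|^{1+\alpha}\phi(x). \]
Then $w\in W^{2,p}$ for some $p>2$, and $\varphi=w|_{\partial M}$ is
smooth. For small $c>0$ the diagonal entries of $\nabla^2w-\psi I$ are at
least $\frac12|y|^{1+\alpha}$ and $c\alpha(1+\alpha)|y|^{\alpha-1}\phi$,
and the off-diagonal entry has size $c(1+\alpha)|y|^\alpha|\phi'|$. So
$\nabla^2w\geq\psi I$ if $c$ is small. Suppose that $u\in C^{1,1}(\bM)$ is
a solution. Then $u\geq w$ by Lemma~\ref{comp}. Also $u(x,0)-x^2$ is convex
and vanishes at $x=\pm1$, so $u(0,0)\leq0$. Hence
\[ u(0,y)+u(0,-y)-2u(0,0)\geq2c\phi(0)|y|^{1+\alpha}, \]
which is impossible.

\smallskip
{\bf (d)} {\em Strictness of the subsolution.} Let $\psi=0$,
$M=\{x^4<y(2-y)\}$ and $\ul u=x^6+2y^2$. Then
$\lambda(\nabla^2\ul u)\in\ol{\Gamma^0}$. The convex function
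$u=(y(2-y))^{3/2}+2y^2$ solves \eqref{weak} and equals $\ul u$ on
$\partial M$, but it is not in $C^{1,1}(\bM)$. Lemma~\ref{comp} applies,
since $x^2+y^2$ satisfies \eqref{strict}, and shows that there is no
solution in $C^{1,1}(\bM)$.

\end{document}
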